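# A converse to the Manin–Drinfeld theorem, and torsion packets on semistable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every modular curve of genus at least 237, two distinct points have torsion difference only if both are cusps. This extends the Coleman–Kaskel–Ribet conjecture, proved by Baker and Tamagawa for the cuspidal packet of $X_0(N)$ with $N$ prime, to all packets on all but finitely many modular curves. More generally, torsion divisors on modular and Shimura curves are cuspidal in a range that is optimal up to the size of the least good prime. We also prove that on a semistable curve over $\mathbb Q$ whose gonality exceeds an absolute constant, every nontrivial torsion packet consists of rational points. The method comes from Minamide's proof of Coleman's ramification conjecture.

## 1. Introduction

Curves are smooth and projective of characteristic zero, and $\gamma(X)$ denotes the geometric gonality. A divisor is *torsion* if it has degree zero and its class has finite order. The *torsion packets* of $X$ are the equivalence classes of the relation "$x-y$ is torsion".

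For $D=\sum n_x x$ put $\|D\|=\sum|n_x|$. If $\deg D=0$, its *length* $\ell(D)=\|D\|/2$ is the degree of its positive part. We use constantly that

$$\text{a principal divisor of length less than }\gamma(X)\text{ is zero.}\tag{G}$$

### 1.1. The problem and previous results

By the Manin–Drinfeld theorem, every cuspidal divisor of degree zero on a modular curve is torsion. We study the converse.

Coleman, Kaskel and Ribet [CKR] conjectured that for prime $N\ge23$ the cuspidal packet of $X_0(N)$ consists of the cusps, together with the hyperelliptic branch points for seven values of $N$. Baker [Ba] and Tamagawa [Ta] proved this. Baker also treated non-cuspidal packets in prime level, and related curves such as $X_0(mN)$ and $X_1(mN)$. These proofs rest on Mazur's study of $J_0(N)$ in prime level; see [BR].

For torsion classes rational over $\mathbb Q$ on quotients of $X_1(N)$, the arguments of [DKSS] and [DS] show that short divisors are cuspidal, and the rational torsion groups are determined in [N+]. I know of no previous general result for arbitrary congruence subgroups, for Shimura curves, or for longer divisors over $\mathbb C$.

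On the local side, Coleman [Co] conjectured that Galois-stable packets are unramified at absolutely unramified primes $p\ge5$ of good reduction. After work of Hoshi [Ho] and others, Minamide [Mi] proved this. For semistable reduction, Tamagawa [Ta] proved unramifiedness when the Jacobian is ordinary, under mild further conditions.

### 1.2. New results

Let $F$ be a totally real field, $B/F$ a quaternion algebra split at exactly one real place, and $U\subset (B\otimes\mathbb A_f)^\times$ a compact open subgroup. Let $X_U/F$ be the associated Shimura curve, compactified by cusps if $B=M_2(\mathbb Q)$. Call a prime $\mathfrak p$ of $F$ *good* if it is odd and unramified over $\mathbb Q$, $B$ splits at $\mathfrak p$, and $U=U^{\mathfrak p}\,\mathrm{GL}_2(\mathcal O_{\mathfrak p})$.

**Theorem 1.** *Let $X$ be a connected component of $X_U(\mathbb C)$, and let $\mathfrak p$ be a good prime of norm $q$. Every torsion divisor $D$ on $X$ with*
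$$2(q+1)\,\ell(D)<\gamma(X)$$
*is supported on the cusps. In particular, $D=0$ if $B$ is a division algebra.*

The range is optimal up to the factor $2(q+1)$, since the difference of two general fibres of a map of degree $\gamma(X)$ to $\mathbb P^1$ is principal.

**Corollary 2.** *Let $\Gamma\subset\mathrm{PSL}_2(\mathbb Z)$ be a congruence subgroup. If $X_\Gamma$ has genus at least $237$, then the cusps form a torsion packet and every other packet is a single point. The same holds for $X_0(N)$ with $N>1155$, for $X_1(N)$ with $N>60$, and for $X_{\rm ns}^+(N)$ with $N\ge41$ prime.*

*On all but finitely many Shimura curves $X_0^\Delta(N)$ over $\mathbb Q$ with $\Delta>1$, every packet is a single point.*

For unramified divisors we can allow arbitrary multiplicities. We use the standard model of $X_\Gamma$ over $\mathbb Q(\zeta_N)$, where $N$ is the level.

**Theorem 3.** *There is an absolute constant $c>0$ with the following property. Let $\Gamma$ have level $N$ and index $\mu\ge2$, and let $p\nmid 2N$ be prime. Let $D$ be a torsion divisor on $X_\Gamma(\overline{\mathbb Q})$ that is fixed by an inertia group at $p$. If $D$ is not cuspidal, its support contains at least $c\mu/(p^2\log\mu)$ non-cuspidal points.*

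One can take $p\ll\log\mu$. Thus a nonzero modular form $f$ on $\Gamma$ with rational Fourier coefficients, of any even weight $w$, has either no zeros in the upper half plane or $\gg\mu/\log^3\mu$ inequivalent zeros, counted *without* multiplicity. To see this, apply the theorem to the divisor of $f^{12}/\Delta^w$.

The next theorem needs no Hecke operators and no ordinarity, and it includes the primes 2 and 3.

**Theorem 4.** *Let $X$ be a geometrically connected curve over a number field $F$. Let $D$ be a divisor on $X_{\overline F}$ such that $\tau D-D$ is torsion for all $\tau\in\mathrm{Gal}(\overline F/F)$. If $\gamma(X)>2^{46\|D\|}$, then the field of definition of $D$ is unramified at every prime of semistable reduction that is unramified over $\mathbb Q$.*

*In particular, let $X/\mathbb Q$ be everywhere semistable with $\gamma(X)>2^{92}$. If $x\ne y$ in $X(\mathbb C)$ and $x-y$ is torsion, then $x,y\in X(\mathbb Q)$.*

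The constant $2^{92}$ is crude. I do not determine the packets on the finitely many modular curves left out by Corollary 2.

### 1.3. The local theorem and the method

Let $k$ be an algebraically closed field of characteristic $p$. Put $W=W(k)$, $K=W[1/p]$ and $I=\mathrm{Gal}(\overline K/K)$, and normalise $v(p)=1$.

**Theorem 5.** *Let $X/K$ be a geometrically connected curve whose Jacobian is semistable. Let $E\neq0$ be a torsion divisor of length $h$ on $X_{\overline K}$ whose class lies in the formal group of the Néron model. Then:*

*(a) $\gamma(X)\le\max(p,4)\,h$ if $p$ is odd, and $\gamma(X)\le16h$ if $p=2$;*

*(b) $\gamma(X)\le2^{23h}$ for every $p$.*

Minamide's idea is that the inertia displacements of a point generate a connected finite flat group killed by $p$. Raynaud's classification allows this group few characters, while the permutation module of the orbit has many. Kummer theory turns the resulting surplus of relations into geometric information, which bounds the orbit. A small orbit then leaves almost no characters.

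We carry this out for divisors. Theorem 1 needs only the first stage, part (a), which extends a theorem of Hoshi [Ho] and uses ideas from [Co], [Ta] and [BR]. Theorem 4 needs the whole argument, part (b). The Hecke argument in §6 follows [DKSS] and [DS]. The $p$-adic logarithm of the Eichler–Shimura operator, used in §7, is in the spirit of [BP].

## 2. Connected $p$-divisible groups

Let $G$ be a connected $p$-divisible group over $W$, and put $G_{\rm tor}=\bigcup_n G[p^n](\overline K)$.

We recall Raynaud's classification [Ra, 1.5.1, 3.3.7]. Let $H$ be a connected finite flat commutative $W$-group such that $H(\overline K)$ is a simple $I$-module. Then $H$ is a one-dimensional $\mathbb F_{p^f}$-vector space scheme for some $f$, with equations
$$X_i^p=c_iX_{i+1}\quad(i\in\mathbb Z/f),\qquad \epsilon_i:=v(c_i)\in\{0,1\}.$$
Scalars act on the $X_i$ through the Teichmüller lifts of the $f$ embeddings $\mathbb F_{p^f}\to k$. Since $H$ is connected, some $\epsilon_i$ equals 1. If all equal 1, then $H$ is multiplicative.

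Put $Q=p^f-1$ and choose $\varpi$ with $\varpi^Q=p$. Units of $W$ are $Q$-th powers, so the equations give, for $0\ne P\in H(\overline K)$,
$$X_i(P)\in W^\times\varpi^{a_i},\qquad a_i=\sum_{j=0}^{f-1}\epsilon_{i+j}\,p^{f-1-j}.\tag{1}$$
In particular $a_i/Q$ lies in the set
$$\mathcal C=\Big\{\sum_{j\ge1}\eta_jp^{-j}:\eta_j\in\{0,1\}\Big\}\setminus\{0\}\ \subset\ \Big(0,\frac1{p-1}\Big].$$

**Lemma 2.1.** *Let $p$ be odd, let $\sigma\in I$ lift a topological generator of tame inertia, and let $p\nmid n$. The number of distinct eigenvalues of $\sigma$ on $G[p](\overline K)$ that are $n$-th roots of unity is at most $n/(p-1)$. It is also at most $2^t$ for any integer $t$ with $n\le p^t$.*

*Proof.* The reduction $\theta(r)$ of $\sigma(p^r)/p^r$ defines an injective homomorphism $\theta:\mathbb Z_{(p)}/\mathbb Z\to k^\times$. Schematic closure turns a composition series of $G[p](\overline K)$ into a filtration of $G[p]$ whose quotients are groups $H$ as above. By (1), the eigenvalues of $\sigma$ on $H(\overline K)$ are the $\theta(a_i/Q)$.

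So it suffices to count $\mathcal C\cap\frac1n\mathbb Z$. The first bound is clear. For the second, two elements of $\mathcal C$ with the same first $t$ digits differ by at most $p^{-t}/(p-1)<1/n$. ∎

Put $\nu=1$ if $p$ is odd, and $\nu=2$ if $p=2$.

**Lemma 2.2.** *Let $M\subset G_{\rm tor}$ be a finite $I$-submodule whose points are defined over $L=K(G[p^\nu])$. Then $pM=0$ if $p$ is odd, and $16M=0$ if $p=2$.*

*Proof.* Let $\Omega=\Omega^1_{\mathcal O_{\overline K}/W}$. For finite $L'/K$, the map $\Omega^1_{\mathcal O_{L'}/W}\otimes\mathcal O_{\overline K}\to\Omega$ is injective [F1, §2]. Pulling back invariant differentials gives an $I$-equivariant homomorphism, functorial in $G$,
$$\delta:G_{\rm tor}\to\mathrm{Hom}_W(\omega_G,\Omega),\qquad\delta(P)(\omega)=P^*\omega.$$
The different $\mathfrak D$ of $L/K$ kills $\delta(M)$. Fontaine's bound [F2, Théorème A and its corollary] gives
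$$v(\mathfrak D)<\nu+\frac1{p-1}.\tag{2}$$

Let $P_0\neq0$ lie in a simple submodule of $G_{\rm tor}$, with schematic closure $H$. Choose $i$ with $\epsilon_{i-1}=1$, so that $p\nmid a_i$. The element $d\varpi$ has annihilator $(\varpi^{Q-1})$. By (1), $d(X_i(P_0))$ therefore has annihilator $(\varpi^{Q-a_i})$. This differential is an $\mathcal O_{\overline K}$-linear combination of the $P_0^*\omega$, because $\omega_G$ generates $\Omega^1_{H/W}$. Hence, for $b\in\mathcal O_{\overline K}$,
$$b\,\delta(P_0)=0\ \Longrightarrow\ v(b)\ge1-\frac{a_i}{Q}\ge1-\frac1{p-1}.\tag{3}$$

Suppose that $p$ is odd and $pM\ne0$. Take such a $P_0$ in $pM$. By (2), there is $b$ with $0\le v(b)<1-\frac1{p-1}$ and $v(pb)\ge v(\mathfrak D)$. Then $b\,\delta(P_0)=0$, contradicting (3).

Now let $p=2$. By (2), $\delta(8M)=0$. Let $G^{\rm m}\simeq\mu_{2^\infty}^s$ be the multiplicative part of $G$. The quotient $G/G^{\rm m}$ has no nonzero multiplicative subgroup, so $a_i<Q$ for all its simple subgroups. By (3), $\delta$ is injective for $G/G^{\rm m}$. Hence $8M\subset G^{\rm m}_{\rm tor}$. Since $d\sqrt{-1}\ne0$ in $\Omega$, no point of order 4 of $G^{\rm m}$ is killed by $\delta$. Thus $16M=0$. ∎

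## 3. Proof of Theorem 5(a)

Write $\gamma=\gamma(X)$. The formal group of the Néron model has finite height. Let $G$ be its connected $p$-divisible group, so that $[E]\in G_{\rm tor}$. By (G), part (a) follows from the next statement.

**Proposition 3.1.** *If $\gamma>4h$, then $pE$ is principal for odd $p$, and $16E$ is principal for $p=2$.*

*Proof.* Let $M$ be the finite $I$-module generated by $[E]$. By Lemma 2.2, it suffices to show that any $\tau\in I$ acting trivially on $G[p^\nu]$ acts trivially on $M$.

Such a $\tau$ acts on $M$ with $p$-power order. If this order is not 1, replace $\tau$ by a power so that it is $p$. On $G_{\rm tor}$ write $\tau=1+p^\nu u$, with $u$ an endomorphism of the Tate module. By the binomial theorem,
$$\tau^p-1=(1+pu')\,p^{\nu+1}u$$
with $u'\in\mathbb Z[u]$. So $p^{\nu+1}u$ kills $M$, and hence so does $(\tau-1)^2=p^{2\nu}u^2$.

For each conjugate $E'$ of $E$, the divisor $(\tau-1)^2E'$ is therefore principal of length at most $4h$. By (G) it is zero, so $\tau^nE'=E'+n(\tau-1)E'$ for all $n$. The orbit of $E'$ is finite, so $\tau E'=E'$. Thus $\tau$ is trivial on $M$, a contradiction. ∎

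## 4. Proof of Theorem 5(b)

We first prove two geometric lemmas over $\overline K$. They take the place of the Plücker formula in [Mi].

**Lemma 4.1.** *If the function field of a curve $Y$ is generated by functions $f_1,\dots,f_j$, all of degree $n\ge1$, then $g(Y)\le(n-1)^2$.*

*Proof.* Use induction on $j$, the case $j=1$ being clear. Let $a$ be the index of the subfield generated by $f_1,\dots,f_{j-1}$. That subfield has genus at most $(n/a-1)^2$. The Castelnuovo–Severi inequality gives
$$g(Y)\le\frac{(n-a)^2}{a}+(a-1)(n-1)\le(n-1)^2.\qquad∎$$

**Lemma 4.2.** *Let $Y$ have genus $g\le g_0$, where $g_0\ge1$. Fix $d_+,d_-\ge0$ with $d=d_++d_-\le2h$. A coset of $\mathrm{Pic}^0(Y)[p]$ contains at most $(6p^2hg_0)^{2h}$ classes $[A_+-A_-]$ with $A_\pm$ effective of degree $d_\pm$.*

*Proof.* The coset has $p^{2g}$ elements, so we may assume $0<d<g$. After translation, the classes $[A_+-A_-]$ form the image $V$ of a generically finite map $\psi:Y^d\to J_Y$. By Poincaré's formula,
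$$\Theta^d\cdot V\le(\psi^*\Theta)^d=\frac{d!\,g!}{(g-d)!}\le(dg)^d.$$
The signs do not affect this computation, because $Y$ and $-Y$ are homologous in $J_Y$.

Embed $J_Y$ by the very ample bundle $[p]^*\mathcal O(3\Theta)$, which is numerically $3p^2\Theta$. Each fibre of $[p]$ is then cut out on $J_Y$ by a linear subspace. By Bézout's theorem it meets $V$ in at most $\deg V\le(3p^2dg)^d$ points. ∎

Suppose now that $\gamma>2^{23h}$. By part (a), $p\ge5$ and $p\ge\gamma/h$. Since $2^{5h}\ge25h^3$, we get
$$\sqrt p>5h\,2^{9h}.\tag{4}$$

Choose $\sigma$ as in Lemma 2.1. After replacing it by its prime-to-$p$ part, all its orbits on $X(\overline K)$ have length prime to $p$. Put $E_i=\sigma^iE$, and let $m$ be the number of distinct $E_i$. Let $\Lambda$ be the group of divisors they generate, and let $M$ now denote the image of $\Lambda$ in the Jacobian. By (G) and Proposition 3.1, $0\ne M\subset G[p](\overline K)$.

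Choose functions $f_i$ with divisors $pE_i$. They generate a $\sigma$-stable subfield $\overline K(Y)\subset\overline K(X)$, corresponding to a map $\pi:X\to Y$. Each $f_i$ has degree $ph$ on $X$. By (4) and Lemma 4.1,
$$\deg\pi\le ph<p^2,\qquad g(Y)\le(ph)^2.$$
Let $Z$ be the set of points $x\in\bigcup_i\mathrm{supp}\,E_i$ whose ramification index $e_x$ under $\pi$ is divisible by $p$. It is a union of at most $2h$ orbits of $\sigma$.

**Step 1: every orbit $O\subset Z$ has at most $4h$ points.**

For $A\in\Lambda$ there is $f_A\in\overline K(Y)^\times$, unique up to a constant, whose divisor on $X$ is $pA$. This defines a linear map
$$\kappa:\Lambda/p\Lambda\to\overline K(Y)^\times/\overline K(Y)^{\times p}.$$
Let $R$ be the kernel of $\Lambda/p\Lambda\to M$. The elements of $\kappa(R)$ become $p$-th powers in $\overline K(X)$. By Kummer theory $|\kappa(R)|\le\deg\pi<p^2$, so $\dim\kappa(R)\le1$.

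Let $\mathrm{res}:\Lambda/p\Lambda\to\mathbb F_p[O]$ be restriction to $O$, and let $V$ be its image. If $\kappa(A)=0$ and $x\in O$, then
$$p\,\mathrm{ord}_xA=e_x\,\mathrm{ord}_{\pi(x)}f_A\equiv0\pmod{p^2}.$$
So $\ker\kappa\subset\ker\mathrm{res}$, and $\dim\mathrm{res}(R)\le1$.

The module $V/\mathrm{res}(R)$ is a quotient of $M$. It is also a subquotient of $\mathbb F_p[O]$, on which the eigenvalues of $\sigma$ are distinct $|O|$-th roots of unity. By Lemma 2.1,
$$\dim V\le1+\frac{|O|}{p-1}\le1+\frac{|O|}{4h}.$$

On the other hand, the coefficients of $E$ have absolute value at most $h<p$. So the vectors $\mathrm{res}(E_i)$, which span $V$, have supports covering $O$. Each support has at most $2h$ points, and hence $\dim V\ge|O|/2h$. The two bounds give $|O|\le4h$.

**Step 2: $m\le p^{9h}$.**

By Step 1, there is a positive integer $s\le(4h)^{2h}$ such that $\sigma^s$ fixes $Z$ pointwise. Outside $\pi(Z)$, the equality $e_x\,\mathrm{ord}_{\pi(x)}f_0=p\,\mathrm{ord}_xE$ shows that all orders of $f_0$ on $Y$ are divisible by $p$. So
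$$\mathrm{div}_Yf_0=C+pA,$$
where $C$ is the part supported on $\pi(Z)$ and $\|A\|\le2h$. Consequently $\mathrm{div}_Yf_{si}=C+p\,\sigma^{si}A$ for all $i$. The classes $[\sigma^{si}A]$ thus lie in one coset of $\mathrm{Pic}^0(Y)[p]$.

If $\sigma^{si}A\sim\sigma^{sj}A$, then
$$E_{si}-E_{sj}=\pi^*(\sigma^{si}A-\sigma^{sj}A)$$
is principal, hence zero by (G). So there are at least $m/s$ distinct classes $[\sigma^{si}A]$. Lemma 4.2 and (4) give
$$m\le(4h)^{2h}(6p^4h^3)^{2h}=(24h^4p^4)^{2h}\le p^{9h}.$$

**Step 3: a short relation.**

The $\mathbb F_p[\sigma]$-module $M$ is cyclic and is killed by $\sigma^m-1$, where $p\nmid m$. Its eigenvalues are therefore distinct. By Lemma 2.1 and Step 2,
$$r:=\dim M\le2^{9h}.$$

The product of the operators $\sigma^{|O|}-1$, over all orbits $O$ meeting $\mathrm{supp}\,E$, kills $M\ne0$. By the first bound in Lemma 2.1, one of these orbits has at least $p-1$ points. The supports of the $E_i$ cover it, so we can choose $n\ge(p-1)/2h$ of the $E_i$ that are linearly independent as divisors.

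Form all sums of $2r$ of these, allowing repetition. By (4), the number of distinct divisors obtained is
$$\binom{n+2r-1}{2r}\ge\Big(\frac{p-1}{4hr}\Big)^{2r}>p^r=|M|.$$
Two of them are therefore linearly equivalent. Their difference is a nonzero principal divisor of length at most $4rh<\gamma$. This contradicts (G) and proves Theorem 5. ∎

## 5. Proof of Theorem 4

We may assume $D\neq0$, so that $X$ has genus at least 2. Let $K$ be the completed maximal unramified extension at the given prime, and let $\mathcal J^0$ be the identity component of the Néron model of the Jacobian $J$.

We claim that $(\tau-1)^2J(\overline K)$ lies in the formal group for every $\tau\in I$. Raynaud's uniformisation [BL] gives an equivariant surjection $\widetilde J(\overline K)\to J(\overline K)$, where $\widetilde J$ is an extension of an abelian scheme by a split torus of some rank $t$. The valuation map $\widetilde J(\overline K)\to\mathbb Q^t$ is $I$-invariant, and its kernel is identified with $\mathcal J^0(\mathcal O_{\overline K})$. Hence $\tau-1$ maps $J(\overline K)$ into $\mathcal J^0(\mathcal O_{\overline K})$. Since $I$ acts trivially on $\mathcal J^0(k)$, the claim follows.

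By Hensel's lemma, a smooth point of the stable reduction lifts to some $x_0\in X(K)$. The divisor
$$E=(\tau-1)^2D=(\tau-1)^2\big(D-(\deg D)x_0\big)$$
is torsion, has length at most $2\|D\|$, and has class in the formal group. By Theorem 5(b), $E=0$. The orbit of $D$ is finite, so $\tau D=D$. This proves the first assertion.

For the second, take $D=x-y$. Torsion classes are algebraic, so by (G) the divisor $D$ is fixed by $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$. Thus $x$ and $y$ are algebraic. The field of definition of $D$ is unramified at every prime, so it is $\mathbb Q$ by Minkowski's theorem. An automorphism fixing $x-y$ fixes both $x$ and $y$. ∎

## 6. Modular and Shimura curves

Fix a good prime $\mathfrak p$ of norm $q$ above $p$. Let $K$ be the completion of $F_{\mathfrak p}^{\rm nr}$, and embed $\overline F$ in $\overline K$. Let $\phi$ be a continuous automorphism of $\overline K/F_{\mathfrak p}$ inducing the $q$-power map on $k$.

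Let $T$ be the Hecke correspondence at $\mathfrak p$, of degree $q+1$. Let $S$ be the automorphism given by a central uniformiser at $\mathfrak p$. They commute and are defined over $F$, and $S$ has finite order.

The curve $X_U$ has a smooth proper model over $\mathcal O_{\mathfrak p}$. The Eichler–Shimura congruence relation says that for every $x\in X_U(\overline K)$,
$$Tx\quad\text{and}\quad a\phi x+q\cdot b\phi^{-1}x\quad\text{have the same reduction as divisors.}\tag{5}$$
Here $a$ and $b$ are fixed powers of $S$, depending only on conventions. For small $U^{\mathfrak p}$ see [DR] and [Ca, §10.3]. The general case follows by taking the quotient by a finite group, which preserves smoothness of relative curves [KM, Notes on Chapters 8 and 10].

Put
$$\Psi=T-a\phi-q\,b\phi^{-1}.$$
Each geometric component $X$ is defined over $K$ and has good reduction. By (5), $\Psi$ sends divisors on $X$ to divisors on the component $X'=a\phi X$ that reduce to zero. We have $\gamma(X')=\gamma(X)$. The operator $\Psi$ preserves torsion divisors, $I$-invariant divisors, and the decomposition into cuspidal and non-cuspidal parts.

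The next lemma is a version of [DS, §2].

**Lemma 6.1.** *If $D$ is a divisor on $X_U(\overline F)$ and $\Psi D=0$, then $D$ is cuspidal.*

*Proof.* Removing the cuspidal part, suppose that $D\neq0$ contains no cusps. We have $T^nD=(a\phi+qb\phi^{-1})^nD$. So all $T^nD$ are supported in one finite set.

Let $[z,\beta]$ be a point of $\mathrm{supp}\,D$ in the complex uniformisation. The rule $g\mapsto[z,\beta^{\mathfrak p}g]$, for $g\in\mathrm{GL}_2(F_{\mathfrak p})$, maps the set of lattices in $F_{\mathfrak p}^2$ onto a subset $\mathcal H$ of $X_U(\mathbb C)$. Both $\mathcal H$ and its complement are $T$-stable. On $\mathcal H$, the correspondence $T$ is induced by summing over the sublattices of index $q$.

The fibres of this map are the orbits of a subgroup $\Sigma\subset B^\times$ fixing $z$. The stabiliser of $z$ lies in a subfield of $B$, so $\Sigma$ lies in a maximal torus of $\mathrm{GL}_2(F_{\mathfrak p})$. It therefore preserves a vertex, an edge or a line of the Bruhat–Tits tree. The distance to this subtree descends to a function $\rho$ on $\mathcal H$.

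Choose $x\in\mathcal H\cap\mathrm{supp}\,D$ with $\rho(x)=n$ maximal, and a lattice $L$ above $x$. There is $L'\subset L$ of index $q$ with $\rho(L')=n+1$. Moreover, $L$ is the only lattice with $\rho\le n$ that contains $L'$ with index $q$. So the image $x'$ of $L'$ occurs in $Tx$, and in $Ty$ for no other $y\in\mathrm{supp}\,D$. Hence $x'\in\mathrm{supp}\,TD$.

By iteration, $\rho$ is unbounded on the supports of the $T^nD$. This is a contradiction. ∎

**Proof of Theorem 1.** Let $h=\ell(D)$. Since $2h<\gamma(X)$, the argument at the end of §5 shows that $D$ is algebraic.

For $\tau\in I$, the displacement $\tau D-D$ is torsion and has length at most $2h$. It reduces to zero, so its class lies in the formal group. Since
$$2h\max(p,4)\le2(q+1)h<\gamma(X),$$
Theorem 5(a) gives $\tau D=D$.

The class of $\Psi D$ is now a $K$-rational torsion point of the formal group of $\mathrm{Jac}(X')$. A formal group over $W$ has no nonzero such points when $p$ is odd. So $\Psi D$ is principal. Its length is at most $2(q+1)h$, so $\Psi D=0$ by (G). Lemma 6.1 completes the proof. ∎

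**Proof of Corollary 2.** Let $\Gamma$ have level $N$ and index $\mu$. Then $X_\Gamma$ is a component of $X_U$, where $U\subset\mathrm{GL}_2(\widehat{\mathbb Z})$ is the preimage of $\pm\Gamma$ modulo $N$. Let $p$ be the least odd prime not dividing $N$. By [Ab] and [KS],
$$\gamma(X_\Gamma)\ge\frac{325}{2^{15}}\,\mu>\frac{\mu}{101}.$$
By Theorem 1 with $\ell(D)=1$, it suffices to check that
$$\mu\ge202(p+1).\tag{6}$$

If $p\ge17$, then $N$ is at least the product of the odd primes below $p$. This product exceeds $202(p+1)$, by inspection for $p=17$ and then by Bertrand's postulate. Larcher's inequality $\mu\ge N$ [La] gives (6).

For $p=3,5,7,11,13$, the required bounds are $808$, $1212$, $1616$, $2424$, $2828$.

- If $g\ge237$, then $\mu\ge12(g-1)\ge2832$.
- For $X_0(N)$, the ratio $\mu/N$ is at least $1,\frac43,\frac85,\frac{64}{35},\frac{64}{35}$, and $N$ is divisible by $1,3,15,105,1155$, respectively. This gives (6) for all $N>1155$ except $N=1260$, where $\mu=3456$.
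- For $X_1(N)$, we have $\mu>0.3N^2$. With the same divisibilities, this gives (6) for all $N>60$ except $N=63$, where $\mu=1728$.
- For $X_{\rm ns}^+(N)$, we have $p=3$ and $\mu=N(N-1)/2\ge820$.

Finally, for $X_0^\Delta(N)$ we have $\gamma\ge\frac{21}{200}(g-1)$ by [Ab, Theorem 1.1]. The genus formula gives $g\gg(\Delta N)^{1/2}$ for large $\Delta N$, while the least good prime is $O(\log\Delta N)$. So Theorem 1 applies for all large $\Delta N$. ∎

## 7. Proof of Theorem 3

Keep the notation of §6, with $X=X_\Gamma$ and $q=p$. Let $C$ be the special fibre of $X'$. We first give a variant of Ogg's argument [Og].

**Lemma 7.1.** *Every nonconstant $g\in k(C)$ has degree at least $\dfrac{(p-1)\mu}{12(p^2+1)}$.*

*Proof.* A supersingular elliptic curve $A$ lies below at least $2\mu/|\mathrm{Aut}\,A|$ points of $C$. By the mass formula, $C$ has at least $(p-1)\mu/12$ supersingular points.

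A supersingular elliptic curve has only one subgroup scheme of order $p$. So at a supersingular point all the reductions in (5) coincide. Hence $\psi=b^{-1}a\,\mathrm{Fr}^2$ fixes these points, where $\mathrm{Fr}$ is the Frobenius endomorphism of the special fibre of $X_U$.

Thus $\psi$ is a $k$-endomorphism of $C$ of degree $p^2$. The maps $g$ and $g\circ\psi$ to $\mathbb P^1$ have different degrees, so they agree at no more than $(1+p^2)\deg g$ points. ∎

Let $D$ have $d\ge1$ non-cuspidal points in its support, and put $E=\Psi D$. Distinct cusps have distinct reductions, so $\Psi$ kills cuspidal divisors by (5). Hence $E$ is supported on at most $n_0=(p+3)d$ points. It is $I$-invariant, reduces to zero, and is nonzero by Lemma 6.1. After multiplying $D$ by an integer, we may write $E=\mathrm{div}f$ with $f\in K(X')$.

Extend $v$ to the valuation of $K(X')$ along $C$, and scale $f$ so that $v(f)=0$. Its reduction has trivial divisor, so it is constant. Since $K$ is complete and $f\notin K$, the integer $v(f-\lambda)$ attains a maximum $\alpha\ge1$ for $\lambda\in K$. After rescaling,
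$$f=1+p^\alpha g,\qquad v(g)=0,$$
and the reduction $\bar g\in k(C)$ is nonconstant by maximality. We now bound its poles.

Fix $\bar x\in C$, with completed local ring $W[[t]]$ on the smooth model. Let $z_1,\dots,z_m$ be the $t$-coordinates of the distinct points of $E$ in this residue disc, and $e_1,\dots,e_m$ their multiplicities. Then $\sum e_j=0$, so Weierstrass preparation gives
$$f=u(t)\prod_{j=1}^m(1-z_j/t)^{e_j},\qquad u\in W[[t]]^\times.$$
If $m=0$, then $\bar g$ is regular at $\bar x$. Assume $m\ge1$.

Work in the $p$-adic completion of $W((t))$. Grouping conjugate $z_j$ shows that the product is $1$ modulo $p$. Hence so is $u$. Put $s_n=\sum_je_jz_j^n$. Since $p$ is odd, taking logarithms gives
$$p^\alpha g\equiv\log u-\sum_{n\ge1}\frac{s_n}{n}\,t^{-n}\pmod{p^{\alpha+1}}.$$
The series $\log u$ has no negative powers of $t$. Therefore $v(s_n/n)\ge\alpha$ for all $n\ge1$, with equality if $\bar g$ has a pole of order $n$ at $\bar x$.

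The polynomial $\prod_j(t-z_j)$ lies in $W[t]$ and is congruent to $t^m$ modulo $p$. So
$$s_{n+m}\in p\,(Ws_n+\dots+Ws_{n+m-1}).$$
By induction, $v(s_n)\ge\alpha+\lfloor(n-1)/m\rfloor$ for all $n\ge1$. The order $n$ of a pole of $\bar g$ at $\bar x$ thus satisfies
$$n\le m\,(v(n)+1).$$
This implies $3^{v(n)}\le n\le m\,2^{v(n)}$, so $v(n)\le3\log m$ and $n\le m(1+3\log n_0)$.

Summing over the residue discs and applying Lemma 7.1,
$$\frac{(p-1)\mu}{12(p^2+1)}\le\deg\bar g\le n_0\,(1+3\log n_0),\qquad n_0=(p+3)d.$$
If $n_0\le\mu$, this gives $d\ge c\mu/(p^2\log\mu)$ for an absolute constant $c>0$. If $n_0>\mu$, that bound is immediate. ∎
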